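# On the equations of moduli of rank two bundles

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the ring of rank two theta functions of a smooth complex projective curve of genus at least two. We prove that, for every curve and every determinant, this ring has generators of level at most 2 and relations of level at most 4. It follows that the moduli space of bundles of odd degree, in its theta embedding, always has its ideal generated by quadrics. If the curve has no vanishing thetanull, then the ideal of $SU_C(2)$ in $|2\Theta|$ is generated by cubics and quartics, and quartics are needed in every genus $g\ge3$.

## 0 Introduction

The theorems of Petri on canonical curves, and of Mumford and Kempf on abelian varieties, bound the degrees of defining equations by a small constant. They apply to each individual variety, with explicit exceptions. In this paper we prove a theorem of the same kind for moduli of rank two bundles on a curve.

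Our starting point is the work of Buczyńska and Wiśniewski [BW], which was motivated by the ideals of binary symmetric models of 3-valent trees. They showed that these models are Fano varieties of index 4, that models with the same number of leaves deform to one another, and they asked about the general deformation. Sturmfels and Xu [SX] and Manon [M1] found deformations in the theory of rank two bundles. In particular the model of a 3-valent graph of genus $g$ without leaves, in the sense of [Bu], is a toric degeneration of the Fano variety $SU_C(2)$. We take up the question about equations at this end of the family.

Let $C$ be a smooth curve of genus $g\ge2$, let $\Lambda$ be a line bundle of degree $d$, and let $M$ be the moduli space of semistable rank two bundles with determinant $\Lambda$. Let $R=\bigoplus R_k$ be the section ring of the ample generator of $\operatorname{Pic}M$, graded by level. The generator has level 1 if $d$ is even and level 2 if $d$ is odd.

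The main result, 4.2, is that **for every $C$ and $\Lambda$ the relations of $R$ are generated in level at most 4**. The first step of the argument shows that the generators have level at most 2. Thus for odd $d$ the ideal of $M$ is generated by quadrics, 4.3. For even $d$ and $C$ without a vanishing thetanull it is generated by cubics and quartics, 4.4. The latter statement extends to all genera the description of $SU_C(2)$ in genus 3 as the Coble quartic.

Genus 2, and genus 3 with trivial determinant, are treated in [NR1, NR2]. Very ampleness is settled in [BV1, BV2, vGI]. For trivial determinant, Beauville [B1] proved that $S^2R_1\to R_2$ is an isomorphism exactly when there is no vanishing thetanull. Van Geemen and Previato [vGP] proved that $S^4R_1\to R_4$ is then surjective, and Oxbury and Pauly [OP] studied the cubic equations in genus 4. See also the survey [B2].

The closest results concern a *generic* curve. Abe [A] proved projective normality. Manon [M2] proved that section rings of even level have relations of degree at most three, and that squares of effective line bundles give Koszul rings. To our recollection he also obtained the level bounds 2 and 4 for generic pointed curves. These arguments degenerate $C$ to a graph, so they do not apply to a prescribed smooth curve.

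We keep the curve fixed, and graphs enter in another way. By strange duality, a relation of level $k$ is an obstruction to gluing theta functions given on the decomposable symplectic bundles of rank $2k$. We expand these functions around sums of $k$ rank two bundles. The terms are indexed by graphs with $k$ vertices, and only connected graphs can obstruct. An edge contributes a square root of $K_C(-Y)$, where $Y$ records the edges meeting it, and such a square root usually has no sections.

The use of symplectic bundles is suggested by Beauville's symplectic strange duality [B3], and the expansion is modelled on correlation functions in conformal field theory. The deep results that we quote are strange duality [MO], the identification of theta functions with conformal blocks [KNR, LS], and Teleman's vanishing theorem [T].

The paper is arranged in four sections. The first sets up the expansion and shows that formal theta functions are algebraic. The second computes the contributions of a vertex and of an edge. The third disposes of the obstructions, and the fourth contains the main results. The appendix has a lemma on square roots of line bundles and a count showing that the bound 4 is sharp. We do not treat higher syzygies or parabolic bundles.

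### 0.1 Notation

- We work over $\mathbb C$. The canonical bundle of $C$ is $K$, the Jacobian is $J$, and $N=K\otimes\Lambda^{-1}$. Until 4.2 we assume $g\ge3$.
- For a family $F$ of bundles on $C$ we put $D(F)=\det R\Gamma(C,F)^{-1}$.
- $\mathcal M$ is the stack of rank two bundles $E$ with determinant $\Lambda$, and $\mathcal L=D(E)$. Then $R_k=H^0(\mathcal M,\mathcal L^k)$, see [DN, LS].
- $\Delta$ is the sum of the diagonals in a power of $C$, and $\mathfrak S_a$ is the symmetric group.
- Graphs have no loops. Two edges are *parallel*, *adjacent* or *disjoint* if they have two, one or no common ends. A *star* is a connected graph in which one vertex lies on all edges. It is *simple* if it has no parallel edges.

## 1 Preliminaries: symplectic bundles.

**Summary:** Linear forms on $R_k$ give sections of a line bundle on the stack of symplectic bundles of rank $2k$. Such sections can be constructed order by order along the sums of rank two bundles.

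### 1.1 Pfaffians and strange duality.

**Notation 1.1.** Let $\mathcal S_k$ be the stack of bundles $F$ of rank $2k$ with a symplectic form with values in $N$. It is smooth and connected. Put $\mathcal D=D(F)$ and $\mathcal S=\mathcal S_1$.

For a partition $\pi$ of $\{1,\dots,k\}$ into blocks $B$, put $\mathcal S_\pi=\prod_B\mathcal S_{|B|}$. We call $\pi$ *proper* if it has at least two blocks. Orthogonal sum maps $\mathcal S_\pi$ to $\mathcal S_k$, and to $\mathcal S_{\pi'}$ whenever $\pi$ refines $\pi'$. We refer to pull-back by these maps as restriction. The restriction of $\mathcal D$ is the external product of the bundles $\mathcal D$, and we denote it by $\mathcal D$ again.

The automorphism $-1$ acts on $\mathcal L^k$, and on $\mathcal D$ over $\mathcal S_k$, by $(-1)^{kd}$. So there are no sections unless $kd$ is even. In that case $\chi(F)$ is even, and reordering such summands introduces no signs.

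**Construction 1.2.** The bundle $E\otimes F$ has a symmetric form with values in $K$. Hence the canonical section of $D(E\otimes F)\cong\mathcal L^{2k}\boxtimes\mathcal D^2$ is the square of a Pfaffian section, [LS, Sect. 7]:
$$\mathrm{pf}_k\in H^0(\mathcal M\times\mathcal S_k,\mathcal L^k\boxtimes\mathcal D)=R_k\otimes H^0(\mathcal S_k,\mathcal D).$$
Comparing squares shows that $\mathrm{pf}_{a+b}$ restricts on $\mathcal S_a\times\mathcal S_b$ to a nonzero multiple of $\mathrm{pf}_a\,\mathrm{pf}_b$. We normalize on sums of blocks of size 1 if $d$ is even, and of size 2 if $d$ is odd. Then
$$\mathrm{pf}_{a+b}(F'\oplus F'')=\mathrm{pf}_a(F')\cdot\mathrm{pf}_b(F''),\tag{1}$$
where the product is taken in $R$.

For $kd$ even let $\mathcal G_k$ be the stack of semistable bundles $G$ of rank $k$ with $\chi(E\otimes G)=0$. Let $h:\mathcal G_k\to\mathcal S_k$ send $G$ to $G\oplus(N\otimes G^*)$. By Serre duality $h^*\mathcal D\cong D(E\otimes G)$ for a fixed $E$. Up to a constant, $\theta_G=\mathrm{pf}_k(h(G))$ is the usual theta function, which vanishes where $H^0(E\otimes G)\ne0$.

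**Theorem 1.3** (strange duality, [MO, Thms. 2 and 4]). *The map $R_k^*\to H^0(\mathcal G_k,h^*\mathcal D)$ sending $\varphi$ to $G\mapsto\varphi(\theta_G)$ is an isomorphism. In particular the $\theta_G$ span $R_k$.*

### 1.2 The neighbourhood of split bundles.

Put $\mathcal Z=\mathcal S^k$, with universal bundles $F_1,\dots,F_k$. Let $\mathcal Z^{ss}$ be the open substack where all $F_i$ are semistable. Let $\mathcal Z^\circ$ be the open substack where all $F_i$ are simple and $\operatorname{Hom}(F_i,F_j)=0$ for $i\ne j$.

**Lemma 1.4.** *The complements of $\mathcal Z^{ss}$ and of $\mathcal Z^\circ$ have codimension at least 3.*

*Proof.* We have $\dim\mathcal S=3g-3$. Line bundles $\xi$ form a stack of dimension $g-1$. If $e=\deg\xi^2N^{-1}$, then extensions of $N\xi^{-1}$ by $\xi$ form a stack of dimension $g-1-e$. So the unstable bundles have dimension at most $2g-3$.

A bundle which is not simple either splits or has a nonzero nilpotent endomorphism. In the second case the kernel $\xi$ has $\xi^2N^{-1}$ effective, so it moves in dimension at most $e-1$. Both loci have dimension at most $g-1$.

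A nonzero map $F_i\to F_j$ is an isomorphism or has rank one. In the second case its kernel $\xi$ and saturated image $\xi'$ have $\xi\xi'N^{-1}$ effective, say of degree $b$. Such pairs have dimension at most $(g-1)+(b-1)+(2g-2-2b)$. In both cases the codimension in $\mathcal S^2$ is at least $3g-3$. □

Thus $H^0$ and $H^1$ of a vector bundle are the same on $\mathcal Z$, $\mathcal Z^\circ$, $\mathcal Z^{ss}$ and $\mathcal Z^\circ\cap\mathcal Z^{ss}$, and the restriction maps between these stacks are injective on $H^2$. This remains true after multiplying by a smooth variety. We take direct images over $\mathcal Z^{ss}$. It has a projective good moduli space, so derived direct images of vector bundles are perfect complexes compatible with base change.

**Construction 1.5.** At a point of $\mathcal Z^\circ$ the symplectic bundle $F=\bigoplus F_i$ has automorphism group $\mu=\{\pm1\}^k$. Étale locally $\mathcal S_k$ is a quotient $[U/\mu]$, where $U$ is smooth with tangent space
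$$\bigoplus_iH^1(\mathfrak{sl}\,F_i)\ \oplus\ \bigoplus_{i<j}H^1(F_i\otimes F_j\otimes N^{-1}).$$
An element $(\epsilon_1,\dots,\epsilon_k)\in\mu$ acts trivially on the first sum, and by $\epsilon_i\epsilon_j$ on the summand $ij$. The fixed locus of the subgroup of elements constant on the blocks of $\pi$ is a chart of $\mathcal S_\pi$, because over it the family splits into eigenbundles.

In particular $\mathcal Z^\circ\to\mathcal S_k$ is unramified. Its conormal bundle is the sum of the bundles
$$P_{ij}=H^0(C,\Lambda\otimes F_i\otimes F_j).$$
Let $\widehat{\mathcal O}$ be the structure sheaf of its formal neighbourhood, and let $\mathfrak m$ be the ideal of $\mathcal Z^\circ$. Let $\mathcal I$ be the intersection of the ideals of $\mathcal S_\pi$ over all proper $\pi$, and put $\mathcal I_n=\mathcal I\cap\mathfrak m^n$. For a graph $\Gamma$ on $\{1,\dots,k\}$ with $a_{ij}$ edges between $i$ and $j$ we put $P^\Gamma=\bigotimes_{i<j}S^{a_{ij}}P_{ij}$.

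A family of sections $s_\pi\in H^0(\mathcal S_\pi,\mathcal D)$, indexed by proper partitions, is *compatible* if $s_{\pi'}$ restricts to $s_\pi$ whenever $\pi$ refines $\pi'$.

**Lemma 1.6.** *We have $\mathcal I_n/\mathcal I_{n+1}=\bigoplus P^\Gamma$, where the sum is over connected graphs with $n$ edges. A compatible family defines a section of $\mathcal D\otimes\widehat{\mathcal O}/\mathcal I$ which restricts to each $s_\pi$.*

*Proof.* Choose local normal coordinates which are eigenfunctions of $\mu$. Each belongs to a pair $ij$, so each monomial has a graph. The ideal of $\mathcal S_\pi$ is generated by the coordinates which join different blocks. Hence $\mathcal I$ consists of the series whose monomials have connected graphs.

In a compatible family, a monomial with a disconnected graph has the same coefficient in every $s_\pi$ in which it can occur. Indeed, all these $\pi$ are refined by the partition into connected components. So locally there is a unique section modulo $\mathcal I$ with the required restrictions, and these sections glue. □

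**Proposition 1.7.** *Let $\sigma\in H^0(\mathcal Z^\circ,\mathcal D\otimes\widehat{\mathcal O})$. Then $\sigma$ is the expansion of a section of $\mathcal D$ on $\mathcal S_k$.*

*Proof.* Fix $p\in C$ with a local coordinate $z$, a point $F=\bigoplus F_i$ of $\mathcal Z^\circ$, and formal trivializations of the $F_i$ at $p$. Modifications of $F$ at $p$ give a formally smooth map from the affine Grassmannian $\mathrm{Gr}$ of $\mathfrak g=\mathfrak{sp}_{2k}$ to $\mathcal S_k$. The pull-back of $\mathcal D$ has level one. Its formal sections at the base point are the linear forms on the level one vacuum module $\mathbb V=U(\widehat{\mathfrak g})v$, induced from $\mathfrak g[[z]]$. Those coming from $\mathcal S_k$ are invariant under $\mathfrak a=H^0(C\setminus p,\mathfrak{sp}\,F)$.

Let $e\in\widehat{\mathfrak g}$ be $z^{-1}$ times a root vector of $\mathfrak{sl}\,F_1$. This root is long, so the integrable quotient of $\mathbb V$ is $\mathbb V/U(\widehat{\mathfrak g})e^2v$, by [K, Cor. 10.4]. By [KNR, LS], the $\mathfrak a$-invariant forms on this quotient are exactly the germs of elements of $H^0(\mathcal S_k,\mathcal D)$. For odd $d$ this is the parabolic case of [LS]: twist $N$ to $\mathcal O(p)$ and modify along a Lagrangian subspace at $p$.

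So we have to show that the form defined by $\sigma$ kills $U(\widehat{\mathfrak g})e^2v$. The closure of the orbit of the base point under $\exp(te)$ is a line $\ell\subset\mathrm{Gr}$, on which $\mathcal D$ has degree one. Only $F_1$ is modified along $\ell$.

We may assume that $\ell$ maps into $\mathcal Z^\circ$. Indeed, for fixed $t\in\mathbb P^1$ the modified bundle is a smooth function of $F$ and its trivialization. By 1.4 the bad choices have codimension at least 3, and $t$ moves in a curve.

Now $\sigma$ pulls back to the formal neighbourhood of $\ell$. For $X\in U(\widehat{\mathfrak g})$ the section $X\sigma$ is defined on the same neighbourhood, and restricts to a global section of $\mathcal O_\ell(1)$. Such a section is killed by $e^2$, which is the required vanishing.

We obtain a global section with the same germ at $F$ as $\sigma$. The two agree along all of $\mathcal Z^\circ$, because $\mathcal Z^\circ$ is irreducible and the sheaves $\mathfrak m^n/\mathfrak m^{n+1}$ are locally free. □

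## 2 Theta functions of a graph.

**Summary:** The cohomology of $\mathcal D\otimes P^\Gamma$ is computed on a product of copies of $C$, one for each edge. A vertex contributes classical theta functions of order two. Along an edge, the contributions of its two ends combine into a sum of line bundles.

### 2.1 One vertex.

**Theorem 2.1** ([T] and the Verlinde formula). *Let $x_1,\dots,x_m$ be distinct points of $C$ and let $a_s\in\{1,2\}$. The bundle $\mathcal D\otimes\bigotimes_sS^{a_s}F_{x_s}$ on $\mathcal S$ has $H^1=0$. It has $H^0=0$ if some $a_s=2$. It has $h^0=2^g$ if all $a_s=1$ and $m\equiv d\pmod 2$.*

This is the Borel–Weil–Bott theorem for $SL_2$ at level one, where the weight 2 is singular. The case of odd $d$ reduces to the even one by a Hecke modification at one more point $q$, which inserts a factor $F_q$.

**Construction 2.2.** Let $m\equiv d\pmod2$. Let $\mathcal V$ be the direct image on $C^m$ of $\mathcal D\otimes F_{x_1}\otimes\dots\otimes F_{x_m}$. Since $F_x\otimes F_x=N_x\oplus S^2F_x$, Theorem 2.1 has two consequences.

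- Where no three of the points coincide, the first derived image vanishes, and $\mathcal V$ is locally free of rank $2^g$ and commutes with base change.
- Along $x_s=x_t$ every section of $\mathcal V$ is skew in the factors $s$ and $t$.

Split $\{1,\dots,m\}$ into subsets $I$ and $I'$, and put $X=\sum_Ix_s$ and $X'=\sum_{I'}x_s$. Restrict a section of $\mathcal V$ to the bundles $F=\xi\oplus\xi'$ with $\xi\xi'=N$ and $\deg\xi(-X)=\deg\xi'(-X')$. Then project $F_{x_s}$ to $\xi_{x_s}$ for $s\in I$, and to $\xi'_{x_s}$ for $s\in I'$.

By skewness the result vanishes on the diagonals inside $I$ and inside $I'$. After dividing by these diagonals we get a section of $D(\xi(-X))\otimes D(\xi'(-X'))$. On the Picard variety of $\xi$ this line bundle is a translate of $2\Theta$. So its direct image $\mathcal A_I$ is a vector bundle of rank $2^g$ on all of $C^m$, compatible with base change. We have defined a map $\rho_I:\mathcal V\to\mathcal A_I$.

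**Lemma 2.3.** *For every $I$ the map $\rho_I$ is an isomorphism.*

*Proof.* Take a line bundle $G$ with $\chi(F\otimes G)=m$. Covectors $u_s\in F_{x_s}^*$ define a complex $R\Gamma(F\otimes G)\to\bigoplus G_{x_s}$ of Euler characteristic zero. Its determinant is linear in each $u_s$. So, after trivializing the lines $G_{x_s}$, it is a local section of $\mathcal V$.

The image of this section under $\rho_I$ is the product of the Riemann theta functions of $\xi G(-X)$ and $\xi'G(-X')$. As $G$ varies, these products span each fibre of $\mathcal A_I$, because the divisors $\Theta_a+\Theta_{-a}$ span $|2\Theta|$. Hence $\rho_I$ is surjective. It is injective because $\mathcal V$ is torsion free of the same rank. □

### 2.2 Parallel edges.

**Lemma 2.4.** *Let $Y$ and $Y'$ be effective divisors with $a+\deg Y\equiv a+\deg Y'\equiv d\pmod2$. On $C^a$, with variable point $x$, there is an $\mathfrak S_a$-equivariant decomposition*
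$$\Lambda^{\boxtimes a}\otimes\mathcal V(x,Y)\otimes\mathcal V(x,Y')=\bigoplus\lambda^{\boxtimes a}(-\Delta).$$
*Each $\lambda$ is a line bundle with $\lambda^2\equiv K(-Y-Y')$ modulo torsion in $\operatorname{Pic}C$. The summands are pulled back from the symmetric product, so the action on them is the natural one twisted by the sign.*

*Proof.* Take for $I$ the set of all indices, so that $X$ is the sum of all the points. Then $\mathcal A_I$ comes from the symmetric product, and $\rho_I$ is equivariant up to the sign. The signs of the two factors cancel.

The square roots of $N(-X)$ form a $J[2]$-torsor over the base. On this torsor we can write $N(-X)=\eta^2Q$, where $\eta$ is a family of line bundles on $C$ and $Q$ comes from the torsor. Put $\xi(-X)=\eta\alpha$ and $\xi'=\eta Q\alpha^{-1}$ with $\alpha\in J$. By the theorem of the square, $\mathcal A_I$ pulls back to
$$D(\eta)\otimes D(\eta Q)\otimes H^0(J,2\Theta),$$
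and $J[2]$ acts on $\mathbb PH^0(J,2\Theta)$ by translations.

By Riemann–Roch, in terms of the Deligne pairing, the class of $D(\eta)\otimes D(\eta Q)$ in $\operatorname{Pic}\otimes\,\mathbb Q$ is
$$-\Big\langle\frac{N-X}2,\ \frac{N-X}2-K\Big\rangle=\sum_s\Big(\frac12N-\frac14K\Big)_{x_s}-\frac12\Delta .\tag{2}$$

The torsors for $(x,Y)$ and $(x,Y')$ are isomorphic, because the difference of the two divisors is constant. The commutators of $J[2]$ on $H^0(J,2\Theta)$ are $\pm1$, so on the tensor square they are trivial. Hence the tensor square is a sum of invariant lines. This splits our bundle into line bundles, already on the symmetric product.

By (2) each summand has class $\sum_s\frac12(K-Y-Y')_{x_s}-\Delta$. Torsion line bundles on $C^a$ are external products, and the summands are symmetric. So they have the stated form. □

**Construction 2.5.** Let $\Gamma$ be a graph with set of edges $\mathcal E$. On $\mathcal Z\times C^{\mathcal E}$ put
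$$\mathcal F_\Gamma=\mathcal D\otimes\bigotimes_{e=ij}(\Lambda\otimes F_i\otimes F_j)_{x_e}.$$
On $\mathcal Z^\circ$ we have $H^1(C,\Lambda\otimes F_i\otimes F_j)=0$. So $H^*(\mathcal Z^\circ,\mathcal D\otimes P^\Gamma)$ is the part of $H^*(\mathcal Z^\circ\times C^{\mathcal E},\mathcal F_\Gamma)$ invariant under permutations of parallel edges.

The action of $\mu$ shows that these groups vanish unless every valency is congruent to $d$ modulo 2. From now on we consider only such graphs. By 2.3 the direct image $\mathcal W_\Gamma$ of $\mathcal F_\Gamma$ on $C^{\mathcal E}$ is a vector bundle. It is the tensor product of $\Lambda^{\boxtimes\mathcal E}$ and of one bundle $\mathcal V$ for each vertex.

**Lemma 2.6.** *Suppose that exactly $a$ edges join $i$ and $j$. Fix the coordinates $y_f$ of the other edges at distinct points, and restrict $\mathcal F_\Gamma$ to $\mathcal Z^{ss}\times C^a$. Then the $\mathfrak S_a$-invariant part of its first derived image on $C^a/\mathfrak S_a$ is zero. Consequently the map*
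$$H^q(C^a,\mathcal W_\Gamma)^{\mathfrak S_a}\to H^q(\mathcal Z^{ss}\times C^a,\mathcal F_\Gamma)^{\mathfrak S_a}$$
*is bijective for $q=1$ and injective for $q=2$.*

*Proof.* Represent the invariant part of the derived image locally by a complex $K^0\to K^1\to\cdots$ of free modules, with cohomology $\mathcal H^q$. The sheaf $\mathcal H^1$ is supported where three points coincide at one vertex. This locus has codimension 2, and its components are of the types $x_1=x_2=x_3$ and $x_1=x_2=y_f$.

Outside this locus $\mathcal H^0$ is the bundle to which $\mathcal W_\Gamma$ descends. Since $\mathcal H^0$ is reflexive, this holds everywhere. Hence $K^1/\operatorname{im}K^0$ has projective dimension at most 2, and the associated points of its submodule $\mathcal H^1$ have codimension at most 2.

It suffices to show that $\mathcal H^0\to K^0$ is injective on the fibre at a general point of each component. For then the projective dimension there is at most 1, and the component is not associated to $\mathcal H^1$.

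So let $\sigma$ be an invariant local section of $\mathcal W_\Gamma$ with nonzero value at such a point. We must show that, as a section of $\mathcal F_\Gamma$, it is nonzero modulo the symmetric functions vanishing at the point. Restrict it to split bundles at all vertices, as in 2.2. By 2.3 we get $u\sigma'$, where $\sigma'$ is nonzero on the fibre over the point, and $u$ is the equation of the diagonals by which we divided.

For the first type, put $x_1,x_2$ in $I$ and $x_3$ in $I'$ at the vertex $i$. At the vertex $j$ put $x_1,x_3$ in $I$ and $x_2$ in $I'$. Then $u=(x_1-x_2)(x_1-x_3)$.

For the second type, put $x_1,x_2$ in $I$ and $y_f$ in $I'$ at their common vertex, and separate $x_1$ from $x_2$ at the other end. Then $u=x_1-x_2$.

In both cases $u$ divides the Vandermonde determinant of the colliding variables $x_s$. That determinant is nonzero modulo the symmetric functions, hence so is $u$. □

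### 2.3 One edge.

Let $e=ij$ be an edge and let $y\in C^{\mathcal E\setminus e}$. The factor $\Lambda_{x_e}$ and the factors of $\mathcal F_\Gamma$ involving $F_i$ or $F_j$ form a bundle on $\mathcal S\times\mathcal S\times C$. Let $\Sigma_e\subset C^{\mathcal E\setminus e}$ be the closed set of those $y$ for which this bundle has a nonzero section.

An *$f$-line* is a curve along which only the coordinate $y_f$ varies. If $f$ is disjoint from $e$, then $\Sigma_e$ is a union of $f$-lines.

**Lemma 2.7.**

1. *If $f$ is adjacent to $e$, then $\Sigma_e$ is a proper subset, and it contains no prime divisor which is a union of $f$-lines.*
2. *If at least three edges are adjacent to $e$, then $\Sigma_e$ has codimension at least 2.*

*Proof.* Suppose that at most one pair of coordinates of $y$ coincide. At a vertex containing both these edges we may delete the two factors, since by 2.1 the summand with $S^2F$ has no sections. Let $Y$ and $Y'$ be the divisors of the remaining points at $i$ and at $j$. Base change now holds for all $x_e$. By 2.4, if $y\in\Sigma_e$, then $H^0(\lambda)\ne0$ for some $\lambda$ with $\lambda^2\equiv K(-Y-Y')$.

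This applies to almost all points of a general $f$-line, either in the whole space or in a prime divisor which is a union of $f$-lines. The point $y_f$ occurs exactly once in $Y+Y'$, so A.1(1) gives the first claim.

Suppose that three edges are adjacent to $e$ and that $\Sigma_e$ contains a prime divisor. By the first claim this divisor is not a diagonal, and it projects onto the space of the coordinates other than these three. A general fibre is then a surface in $C^3$. This contradicts A.1(2), since $\deg\lambda\le g-1-\frac32$. □

## 3 Connected graphs.

**Summary:** A connected graph with at least three vertices contributes no sections. With at least five vertices it contributes no obstructions, except possibly if it is a simple star. The classes of simple stars do not survive to the next order.

### 3.1 Vanishing.

**Lemma 3.1.** *Let $\mathcal K$ be a complex on a smooth variety $B$ of positive dimension, locally of the form $K^0\to K^1\to\cdots$ with free terms of finite rank. Suppose that its fibres have $H^0=0$ outside a subset of codimension at least 2. Then a nonzero class in $H^1(B,\mathcal K)$ is nonzero on a general fibre.*

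*Proof.* Removing a closed subset of codimension at least 2 is injective on $H^1$. After this $K^0$ is a subbundle of $K^1$. So $\mathcal H^0=0$, and $\mathcal H^1\subset K^1/K^0$ is torsion free. □

**Proposition 3.2.** *Let $\Gamma$ be a connected graph with $k$ vertices.*

1. *If $k\ge3$, then $H^0(\mathcal Z^\circ,\mathcal D\otimes P^\Gamma)=0$.*
2. *If $k\ge5$ and $\Gamma$ is not a simple star, then $H^1(\mathcal Z^\circ,\mathcal D\otimes P^\Gamma)=0$.*

*Proof.* For $k\ge3$ every edge has an adjacent edge, so all the sets $\Sigma_e$ are proper. This proves (1). For $k\ge5$ the graph either has two disjoint edges or is a star.

Suppose that $e$ and $f$ are disjoint. Then $\Sigma_e$ and $\Sigma_f$ come from subsets of $B=C^{\mathcal E\setminus\{e,f\}}$, which we denote by the same letters. By the Künneth formula, the fibres of $\mathcal F_\Gamma$ over $B$ have $H^0=0$ outside $\Sigma_e\cap\Sigma_f$, and $H^1=0$ outside $\Sigma_e\cup\Sigma_f$.

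Since $k\ge5$, some edge $t$ joins one of the four ends of $e$ and $f$ to a fifth vertex. Say $t$ is adjacent to $e$ and disjoint from $f$. Every component of $\Sigma_f$ is a union of $t$-lines. By 2.7(1), the intersection $\Sigma_e\cap\Sigma_f$ contains no divisor. Now 3.1 gives $H^1=0$.

Suppose next that $\Gamma$ is a star in which some leaf is joined to the centre by $a\ge2$ edges. Let $B$ be the space of the other coordinates. There are at least three other leaves, so by 2.7(2) the fibres over $B$ have $H^0=0$ outside codimension 2.

By 2.6 and 2.4, the $\mathfrak S_a$-invariant $H^1$ of a general fibre is the alternating part of $\bigoplus H^1(C^a,\lambda^{\boxtimes a})$. Here we use that alternating local sections vanish on $\Delta$. For a very general point of $B$ all $H^0(\lambda)$ vanish, by A.1(1). Since $a\ge2$, the group is then zero. We conclude by applying 3.1 to the invariant part of the derived image. □

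### 3.2 Simple stars.

Simple stars have vertices of valency one, so they occur only for odd $d$.

**Lemma 3.3.** *Let $k\ge5$ and $n=k-1$. The coboundary*
$$\delta:H^1(\mathcal D\otimes\mathcal I_n/\mathcal I_{n+1})\to H^2(\mathcal D\otimes\mathcal I_{n+1}/\mathcal I_{n+2})$$
*is injective.*

*Proof.* By 3.2 only simple stars contribute to the source. Take a nonzero class. Number the vertices $0,\dots,n$ so that its component $c$ at the star $\Gamma$ with centre 0 is nonzero.

*Step 1: the shape of $\delta$.* The $\mu$-invariant part of $\widehat{\mathcal O}/\mathfrak m^2$ is the structure sheaf of $\mathcal Z^\circ$. For the same reason, modulo $\mathfrak m^2$ the bundle $\mathcal D$ is pulled back from $\mathcal Z^\circ$. So $\delta$ is obtained by the Leibniz rule from the class of the extension
$$0\to\mathfrak m^2/\mathfrak m^3\to\mathfrak m/\mathfrak m^3\to\mathfrak m/\mathfrak m^2\to0.$$
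By $\mu$-equivariance, its only components are in $\operatorname{Ext}^1(P_{ij},P_{il}\otimes P_{lj})$. Thus $\delta$ replaces an edge by a path of length two, and it lowers no valency.

Let $\Gamma'$ arise from $\Gamma$ by replacing the edge $02$ with the edges $01$ and $12$. In $\Gamma'$ only the vertex 0 has valency at least 4, so no other star contributes to the component at $\Gamma'$. This component is obtained by applying the class $\beta\in\operatorname{Ext}^1(P_{02},P_{01}\otimes P_{12})$ to $c$ and multiplying the two factors $P_{01}$. We will show that it is nonzero.

*Step 2: the class $\beta$.* Let $\pi$ be the partition whose only nontrivial block is $\{0,1\}$, and let $F'$ be the universal bundle of rank 4 on $\mathcal S_\pi$. The conormal bundle of $\mathcal S_\pi$ has the summand $H^0(C,\Lambda\otimes F'\otimes F_2)$. Its restriction to the first neighbourhood of $\mathcal Z^\circ$ in $\mathcal S_\pi$ is a subquotient of $\mathfrak m/\mathfrak m^3$. So $\beta$ is induced by the component
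$$\tau\in H^1(\mathcal Z^\circ\times C,\mathcal Hom(F_0,F_1)\otimes P_{01})=\operatorname{End}(P_{01})$$
of the class of $F'$ as a first order deformation of $F_0\oplus F_1$. This is the Kodaira–Spencer map, hence the identity.

On $\mathcal Z^\circ\times C\times C$ consider $\mathcal Hom(F_0,F_1)\boxtimes(K\otimes\mathcal Hom(F_1,F_0))$, and the simple pole along the diagonal whose residue is the identity tensor. Its coboundary lies in the same group as $\tau$. By Serre duality it is also the identity, up to sign. So $\pm\tau$ is this coboundary.

*Step 3: restriction to a fibre.* Fix very general coordinates $y_2,\dots,y_n$ for the edges at the vertices $2,\dots,n$, in both graphs. Let $x$ be the coordinate of the old edge $01$, and $x'$ that of the new one. Write $\mathcal F,\mathcal W$ and $\mathcal F',\mathcal W'$ for the restricted bundles of $\Gamma$ and $\Gamma'$, over $C$ and $C^2$ respectively. By 2.7(2) and 3.1, the class $c$ restricts to a nonzero element of $H^1(\mathcal F)=H^1(C,\mathcal W)$, again denoted by $c$.

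Let $H\subset C^2$ be the curve $x'=y_2$. The identity tensor identifies $\mathcal F$ with the summand of $\mathcal F'(H)|_H$ which is skew in the two factors $F_{1,y_2}$. Let $\partial$ be the coboundary of
$$0\to\mathcal F'\to\mathcal F'(H)\to\mathcal F'(H)|_H\to0 .$$
By Step 2, our component restricts to the symmetrization of $\pm\partial c$. By 1.4 it suffices to show that this class is nonzero over $\mathcal Z^{ss}$.

By 2.1 the other summand of $\mathcal F'(H)|_H$ has zero direct image. So restriction of sections gives a map $r:\mathcal W'(H)|_H\to\mathcal W$. It is an isomorphism for $x\ne y_2$, hence surjective on $H^1$. It vanishes at $x=y_2$, because a tensor skew in three copies of $F_{1,y_2}$ is zero.

By 2.4 we have $\mathcal W'=\bigoplus\lambda^{\boxtimes2}(-\Delta)$, where $\lambda^2\equiv K(-y_2-\dots-y_n)$. Thus $r$ factors as
$$\bigoplus\lambda(-y_2)\to\bigoplus\lambda\to\mathcal W .$$
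Write $c=r(\tilde c)$. Then the image $(c_\lambda)$ of $\tilde c$ in $\bigoplus H^1(\lambda)$ is nonzero.

The image of $\partial\tilde c$ in $\bigoplus H^2(\lambda^{\boxtimes2})$ is $\pm(c_\lambda\otimes t_\lambda)$, where $t_\lambda\in H^1(\lambda)$ is the class of a simple pole at $y_2$. By A.1(1), applied to $y_3$, we have $H^0(\lambda(y_2))=0$. So $t_\lambda\ne0$.

The sign in 2.4 cancels the sign for exchanging two classes of degree one. Hence $H^2(C^2,\mathcal W')^{\mathfrak S_2}=\bigoplus S^2H^1(\lambda)$, and the symmetrization of $\partial\tilde c$ is $\pm(c_\lambda t_\lambda)\ne0$. By 2.6 it stays nonzero in $H^2(\mathcal Z^{ss}\times C^2,\mathcal F')$. □

## 4 Generators and relations.

**Summary:** Theta functions on symplectic bundles of rank at least 10 can be prescribed on the decomposable bundles in any compatible way. Dually, $R$ has no minimal relations of level at least 5.

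### 4.1 Gluing theta functions.

**Theorem 4.1.**

1. *For $k\ge3$, a section of $\mathcal D$ on $\mathcal S_k$ which vanishes on $\mathcal S_\pi$ for all proper $\pi$ is zero.*
2. *For $k\ge5$, every compatible family $(s_\pi)$ is the restriction of a section of $\mathcal D$ on $\mathcal S_k$.*

*Proof.* In (1) the expansion of the section lies in $\mathcal D\otimes\mathcal I$. By 1.6 and 3.2(1) it vanishes to all orders. So the section is zero.

In (2), Lemma 1.6 gives a section modulo $\mathcal I$. We have $\mathcal I=\mathcal I_{k-1}$, since a connected graph has at least $k-1$ edges. The obstruction to lifting from $\widehat{\mathcal O}/\mathcal I_n$ to $\widehat{\mathcal O}/\mathcal I_{n+1}$ lies in $H^1(\mathcal D\otimes\mathcal I_n/\mathcal I_{n+1})$.

For $n=k-1$ it is the image of the obstruction to lifting two steps at once, which lies in $H^1(\mathcal D\otimes\mathcal I_n/\mathcal I_{n+2})$. So it is killed by $\delta$, and it vanishes by 3.3. For $n\ge k$ there are no simple stars, and the whole group vanishes by 3.2(2).

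We obtain a formal section, which by 1.7 comes from a global section $s$. The sections $s|_{\mathcal S_\pi}$ and $s_\pi$ have the same expansion, and $\mathcal S_\pi$ is smooth and connected. So they are equal. □

### 4.2 The equations.

**Theorem 4.2.** *Let $C$ be any smooth complex projective curve of genus $g\ge2$, and let $\Lambda$ be any line bundle on $C$. Let $S\to R$ be a minimal presentation by a graded polynomial ring, with kernel $I$. Then the variables of $S$ have level at most 2, and $I$ is generated in level at most 4.*

*Proof.* For $g=2$ the space $M$ is $\mathbb P^3$ or a complete intersection of two quadrics in $\mathbb P^5$, by [NR1]. So let $g\ge3$. We need only consider levels $k$ with $kd$ even.

Let $k\ge3$, and let $\varphi\in R_k^*$ vanish on all products of elements of positive level. By (1), the section $\varphi(\mathrm{pf}_k)$ vanishes on $\mathcal S_\pi$ for all proper $\pi$. It is zero by 4.1(1), so $\varphi=0$ by 1.3. Hence there are no generators of level $k$.

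Let $k\ge5$, and let $\psi\in S_k^*$ vanish on $(S_+I)_k$. We have to show that $\psi$ vanishes on $I_k$. Take $r\ge2$ elements $u_i\in R$ of positive levels adding up to $k$, choose homogeneous lifts $\tilde u_i\in S$, and put
$$\psi(u_1,\dots,u_r)=\psi(\tilde u_1\cdots\tilde u_r).$$
This does not depend on the lifts. For a proper partition with blocks $B_1,\dots,B_r$ put
$$s_\pi=\psi(\mathrm{pf}_{|B_1|},\dots,\mathrm{pf}_{|B_r|})\in H^0(\mathcal S_\pi,\mathcal D).$$
By (1) this family is compatible. By 4.1(2) it extends to a section $s$ on $\mathcal S_k$. By 1.3 there is $\varphi\in R_k^*$ with $s(h(G))=\varphi(\theta_G)$ for all $G\in\mathcal G_k$. Taking $G=G'\oplus G''$ we get
$$\varphi(\theta_{G'}\theta_{G''})=\psi(\theta_{G'},\theta_{G''}).$$
The theta functions span $R$ in each positive level. So $\psi$ agrees on $(S_+^2)_k$ with the pull-back of $\varphi$. By minimality $I\subset S_+^2$, hence $\psi$ vanishes on $I_k$. □

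**Corollary 4.3.** *For every $C$ and $\Lambda$, the line bundle of level 2, whose square is the anticanonical bundle, embeds $M$ as a projectively normal variety whose ideal is generated by quadrics. For odd $d$ this is the embedding by the ample generator of $\operatorname{Pic}M$.*

*Proof.* The even part of $S$ is a polynomial ring over a second Veronese ring. So it is generated in level 2, with relations of level 4. The even part of $I$ is generated over it by $I_2$ and $I_4$, because a monomial of odd level contains a variable of level 1. □

**Corollary 4.4.** *Suppose that $C$ has no vanishing thetanull. Then the ideal of the projectively normal variety $SU_C(2)\subset|2\Theta|=\mathbb P^{2^g-1}$ is generated by cubics and quartics. For every $g\ge3$ some quartics are needed.*

*Proof.* By [B1] the map $S^2R_1\to R_2$ is an isomorphism. So all variables of $S$ have level 1, and $I_2=0$. Now apply 4.2. The last claim is A.2. □

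## A Appendix

### A.1 Square roots with moving points

The following is a variant of the Wronskian proof that a line bundle has finitely many Weierstrass points.

**Lemma A.1.** *Fix a line bundle $A$ on $C$. Call $y\in C^n$ special if $H^0(\lambda)\ne0$ for some line bundle $\lambda$ with $\lambda^2\equiv A(-y_1-\dots-y_n)$ modulo torsion.*

1. *If $n=1$ and $\deg\lambda\le g-1$, then there are at most countably many special points.*
2. *If $n=3$ and $\deg\lambda\le g-2$, then the special points lie in a countable union of curves.*

*Proof.* There are countably many torsion bundles, so we may assume that $\lambda^2=A(-\sum y_i)$. The special locus is then closed.

Near a point $y^0$ with distinct coordinates, a branch $\lambda_y$ has the following description. Let $z$ be a coordinate centred at $y_i^0$. A section of $\lambda_y$ is a section of $\lambda_{y^0}$ outside small discs around the $y_i^0$ which, near the boundary of each disc, has the form $(1-y_i/z)^{1/2}f(z)$ with $f$ holomorphic in the disc.

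We can differentiate families of such sections with respect to the parameters. On the $i$-th disc, $\partial/\partial y_i$ acts by
$$f\mapsto\frac{\partial f}{\partial y_i}-\frac f{2(z-y_i)}.$$
It takes a leading term $(z-y_i)^m$ to $-(m+\frac12)(z-y_i)^{m-1}$. So a derivative lowers the order by exactly one at each point which it moves, and it lowers no other order. Orders are taken for general values of the parameters.

(1) If all points were special, there would be a local family of nonzero sections. Its derivatives are regular outside $y_1$ and have every order $\le0$ at $y_1$. So $h^0(\lambda(ty_1))\ge t+1$. For large $t$ this gives $\chi(\lambda)\ge1$, a contradiction.

(2) Suppose that the special locus contains an irreducible surface. By (1) it contains no curve along which only one coordinate varies. So near a general point the $y_i$ are distinct, and the surface is a graph $y_3=\phi(y_1,y_2)$ with both partial derivatives nonzero. Let $\nabla_1$ and $\nabla_2$ be the two derivatives along this graph.

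Consider families of sections which are regular outside $y_3$, with coefficients meromorphic in the parameters. Let $O\subset\mathbb Z$ be the set of their orders at $y_3$. It contains some $m\ge0$. Call $a\in O$ *exceptional* if $a-1\notin O$.

Let $s$ have an exceptional order $a$. Then $s$ vanishes neither at $y_1$ nor at $y_2$. Otherwise $\nabla_1s$ or $\nabla_2s$ would be regular outside $y_3$ and have order $a-1$. So $\nabla_is$ has a simple pole at $y_i$, while $\nabla_1\nabla_2s$ has at most simple poles at $y_1$ and $y_2$. Subtracting multiples of $\nabla_1s$ and $\nabla_2s$ removes these poles and leaves order $a-2$ at $y_3$. Hence $a-2\in O$.

There cannot be two exceptional orders $a'<a$. Indeed, subtracting a multiple of $s$ from a section of order $a'$ would make it vanish at $y_1$ without changing its order. So $O$ misses at most one integer below $m$. This gives $h^0(\lambda(ty_3))\ge t$, and therefore $\chi(\lambda)\ge0$, a contradiction. □

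### A.2 Counting quartics

**Proposition A.2.** *If $g\ge3$ and $C$ has no vanishing thetanull, then the ideal of $SU_C(2)$ has at least*
$$\Big(\frac{5+\sqrt5}2\Big)^{g-1}+\Big(\frac{5-\sqrt5}2\Big)^{g-1}-\frac{3^g+1}2>0$$
*minimal generators of degree four.*

*Proof.* We count invariants of the Heisenberg group, using dimensions recalled in [OP, Sect. 3]. The invariants in $S^4R_1$ have dimension $b=(2^g+1)(2^{g-1}+1)/3$, which equals $2^{-g}\dim S^3R_1$. The invariants in $R_4$ have dimension $(3^g+1)/2$. So those in $I_4$ have dimension $b-(3^g+1)/2$.

The representation $I_3$ is a sum of copies of $R_1^*$. So the invariants in $R_1\otimes I_3$ have dimension $b-2^{-g}\dim R_3$. The difference of the two dimensions is $2^{-g}\dim R_3-(3^g+1)/2$, which is the stated number by the Verlinde formula. It equals 1 for $g=3$. For $g\ge4$ the first term alone exceeds $(3^g+1)/2$. □

For $g=3,4,5$ the bound is $1,9,53$. In genus 3 the generator is the Coble quartic.
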